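\documentclass[oneside]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[hidelinks]{hyperref}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\BF}{\mathbb F}
\newcommand{\BG}{\mathbb G}
\newcommand{\BK}{\mathbb K}
\newcommand{\SF}{\mathscr F}
\newcommand{\SL}{\mathscr L}
\newcommand{\CT}{\mathcal T}
\newcommand{\CU}{\mathcal U}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Algebraic relations between Tannakian Frobenius classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a theorem of Manin--Mumford type for the Frobenius classes which Katz attaches to a perverse sheaf on $\BG_m$ and the multiplicative characters of a finite field. In fixed characteristic, an algebraic relation between these classes forces a small multiplicative relation involving at most two of the characters. This gives non-vanishing for individual characters far below the square-root range. It also shows that the Mellin transform of an irreducible sheaf with connected, non-trivial monodromy group determines a character of large order up to Frobenius and boundedly many choices. The proof studies random products of Dwork operators.
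\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Many exponential sums over finite fields depend on a multiplicative character. Let $k$ be a field with $q$ elements and characteristic $p$, let $k_n$ be its extension of degree $n$, and put $Q:=q^n$. A perverse sheaf $M$ on $\BG_{m,k}$ with trace function $t_M$ has the Mellin transform
\[
S(M,\chi):=\sum_{x\in k_n^*}\chi(x)t_M(x),\qquad \chi\in\widehat{k_n^*}.
\]
Gauss sums and Jacobi sums are of this form. For $p$ odd and $a\in k^*$, so are the normalized hypergeometric sums $\mathrm{Hyp}(a,\chi)$, proportional to
\[
\sum_{x_1\cdots x_7=ax_8}\psi(x_1+\dots+x_7-x_8)\,\chi\Big(\frac{x_4x_5}{x_6x_7}\Big)\lambda_2(x_8),
\]
for $\chi$ different from the quadratic character $\lambda_2$.

Katz \cite{Katz} writes $S(M,\chi)$ as the trace of a conjugacy class $\theta_\chi$ in the Tannakian monodromy group $G$ of $M$, and proves that these classes equidistribute. For the sums $\mathrm{Hyp}(a,\chi)$, Zurbuchen \cite{Zur} shows that $G=G_2$ for every $a$ when $p$ is large. The equidistribution theorem has since been extended to all connected commutative groups \cite{FFK,Zur2} and made uniform on tori \cite{BS}.

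These results concern almost all characters. They leave open the basic questions about a given one. Is $S(M,\chi)$ zero? Can it equal $S(M,\chi')$? What is its degree over $\BQ$? Each question asks whether some polynomial $F$ vanishes at a tuple $(\theta_{\chi_1},\dots,\theta_{\chi_s})$.

The standard approach, familiar from Rohrlich's work on twisted $L$-values \cite{Roh}, is to average over the Galois conjugates of the tuple. Deligne's estimates control this average when the orbit has more than $Q^{s/2+\varepsilon}$ elements. For $s=1$ this handles characters of order at least $Q^{1/2+\varepsilon}$. For $s\ge2$ it handles nothing, because an orbit has fewer than $Q$ elements. As far as we know, individual results beyond this range depend on explicit congruences, such as Stickelberger's for Gauss sums. Rojas-Le\'on \cite{RL} has determined the monomial relations between Gauss sums which hold for almost all characters.

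We treat arbitrary sheaves, arbitrary relations and individual characters.

\begin{definition}\label{special}
A tuple $(\chi_1,\dots,\chi_s)$ of characters of $k_n^*$ is \emph{$\varepsilon$-special} if there are integers $m$ and $0<|a|,|b|\le Q^\varepsilon$ such that one of the following holds:
\begin{enumerate}
\item $\chi_i^{a(p^m\pm1)}=1$ for some $i$, and $1<p^m<Q$;
\item $\chi_i^a=\chi_j^{bq^m}$ for some $i\ne j$.
\end{enumerate}
\end{definition}

Let $M_1,\dots,M_s$ be perverse sheaves which are pure of weight zero and have Tannakian monodromy groups $G_1,\dots,G_s$ (see Section \ref{classes}). Let $F$ be a $\overline\BQ$-linear combination of characters of $G_1\times\dots\times G_s$ which does not vanish identically on any connected component.

\begin{theorem*}[Theorem \ref{main}]
Let $\varepsilon>0$ and let $n$ be large. Every tuple of good characters of $k_n^*$ with $F(\theta_{\chi_1},\dots,\theta_{\chi_s})=0$ is $\varepsilon$-special.
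\end{theorem*}

Both kinds of exception occur. The Gauss sum of a non-trivial character with $\chi^{\sqrt Q+1}=1$ equals $\pm\sqrt Q$, and Ulmer's curves of large rank \cite{Ulm} come from central zeros at such characters. The identity $\theta_{\chi^q}=\theta_\chi$ and the Hasse--Davenport product formula give exceptions of the second kind. The theorem is thus an analogue of the Andr\'e--Oort theorem for products of modular curves \cite{Pila}, with the classes $\theta_\chi$ in place of singular moduli.

For $s=1$, the theorem shows that only $Q^{o(1)}$ characters satisfy $F(\theta_\chi)=0$ when $[k_n:\BF_p]$ is prime (Corollary \ref{count}). The Galois average gives $Q^{1/2+o(1)}$. If $G$ is connected and its defining representation has no zero weight, one can take $F(g)=\det(1-g)$, whose value at $\theta_\chi$ is the central value of the twisted $L$-function.

For $s=2$ and characters of large order, the exponents can be bounded absolutely (Theorem \ref{pairs}). This answers the second and third questions above for all but $Q^{1/2+\varepsilon+o(1)}$ characters.

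\begin{theorem*}[Corollary \ref{degree}]
Let $M$ be irreducible, with connected and non-trivial Tannakian monodromy group, and let $\varepsilon>0$. There is a constant $C$ such that, if $n\ge C$ and $\chi,\chi'$ have order at least $Q^{1/2+\varepsilon}$, then
\[
S(M,\chi)=S(M,\chi')\quad\Longrightarrow\quad \chi'^{\,a}=\chi^{\pm ap^m}\ \text{ for some $m$ and some }1\le a\le C.
\]
If $\chi$ has order $d\ge Q^{1/2+\varepsilon}$, then $[\BQ(S(M,\chi)):\BQ]\asymp\varphi(d)/n$.
\end{theorem*}

Both theorems apply to $\mathrm{Hyp}(a,\chi)$ in every odd characteristic. Indeed, the underlying sheaf is irreducible and its group is $G_2$ or $\mathrm{PGL}_2$ \cite[Ch.~25 and 27]{Katz}.

Our results are ineffective, and the characteristic has to stay fixed. We do not prove that small Galois orbits equidistribute, only that they avoid proper subvarieties.

The proof is $p$-adic. Write $\chi$ as a power of the Teichm\"uller character and expand the exponent in base $q$. Dwork's trace formula expresses $S(M,\chi)$ through a product of fixed compact operators, one for each digit. For typical digits, the Frobenius eigenvalues are read off from an element of a fixed algebraic group (Section \ref{random}). We then construct a grid of Galois conjugates on which a short block of digits varies additively, while every long block is constant along one axis. The long blocks have too few parameters to compensate for the short one (Sections \ref{additive} and \ref{relations}). So a relation at one non-special tuple spreads to $Q^{s-o(1)}$ tuples, which equidistribution forbids.

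Several ingredients are adapted from elsewhere. Eliminating blocks of digits one at a time is Spiegelhofer's method for the Thue--Morse sequence \cite{Spi}. Functions which ignore one coordinate are the cylinder functions of multiparty communication \cite{BNS}. Section \ref{random} uses Raghunathan's proof of the Oseledets theorem \cite{Rag} and an ultrametric form of the avalanche principle \cite{GS}. The commutators of faces in Section \ref{additive} come from Host and Kra \cite{HK}.

\begin{center}\textbf{Notation}\end{center}
\begin{itemize}
\item We fix isomorphisms $\overline\BQ_\ell\cong\mathbb C\cong\overline\BQ_p$. Purity includes algebraicity of the Frobenius eigenvalues.
\item Absolute values are $p$-adic in Sections \ref{dwork}--\ref{relations}, and complex elsewhere and for real numbers. Logarithms of norms are to base $p$.
\item A \emph{word} is a finite string of digits in $\{0,\dots,q-1\}$. Its length is $|w|$. Its value in base $q$, with the most significant digit first, is $[w]$.
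\item $\chi_w$ is the $[w]$-th power of the Teichm\"uller character of $k_{|w|}^*$.
\item $\rk N$ is the generic rank of a perverse sheaf $N$, and $\SL_\chi$ is the Kummer sheaf of $\chi$.
\item $R_u(H)$ is the unipotent radical of an algebraic group $H$, and $H^0$ is its identity component.
\end{itemize}

\section{The Frobenius conjugacy classes}\label{classes}
We recall the formalism of \cite[Ch.~2--7]{Katz}. Let $M$ be a perverse sheaf on $\BG_{m,k}$ which is pure of weight zero and has no geometric subquotient of Euler characteristic zero. We always assume that its geometric and arithmetic Tannakian monodromy groups coincide, and write $G$ for this reductive group. We use three facts.
\begin{enumerate}
\item An irreducible representation $\Lambda$ of $G$ corresponds to a geometrically irreducible perverse sheaf $N_\Lambda$, pure of weight zero and of Euler characteristic $\dim\Lambda$. Tensor product corresponds to convolution. If $\Lambda$ is non-trivial, then $|t_{N_\Lambda}(1)|\le \rk(N_\Lambda)Q^{-1/2}$.
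\item All characters are \emph{good}, except for boundedly many of bounded order. A good $\chi$ defines a class $\theta_\chi$ in a maximal compact subgroup of $G$, with $\Tr\Lambda(\theta_\chi)=S(N_\Lambda,\chi)$. For every $\chi$ we have $|S(N_\Lambda,\chi)|\le\dim\Lambda$.
\item The ratio $\rk(N_\Lambda)/\dim\Lambda$ is subadditive under tensor product. This follows from the Euler--Poincar\'e formula for a generic stalk of the convolution; see \cite[Ch.~28]{Katz}.
\end{enumerate}
We need equidistribution with a power saving. Let $M_i$, $G_i$ and $F$ be as in the introduction.

\begin{proposition}\label{saving}
There is $c>0$ such that $F(\theta_{\chi_1},\dots,\theta_{\chi_s})=0$ for at most $O(Q^{s-c})$ tuples of good characters.
\end{proposition}
\begin{proof}
Let $U$ be a maximal compact subgroup of $\prod G_i$, of dimension $d$, with a bi-invariant metric. By (1) and (2), the mean of a non-trivial irreducible character $\Lambda=\boxtimes\Lambda_i$ over the good tuples is
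\[
\ll Q^{-1/2}\dim\Lambda\,\Big(1+\sum_i\rk(N_{\Lambda_i})/\dim\Lambda_i\Big).
\]
Let $V_i$ be the defining representation of $G_i$, and put
\[
\phi(g):=\prod_i\frac{|1+\Tr(g_i|V_i)|^2}{(1+\dim V_i)^2}.
\]
Then $\phi^N=\sum c_\Lambda\Tr\Lambda$ with $c_\Lambda\ge0$ and $\sum c_\Lambda\dim\Lambda=1$. By (3), the errors above, weighted by $c_\Lambda$, sum to $O(NQ^{-1/2})$.

The zero set $Z$ of $F$ in $U$ is real algebraic and nowhere dense, so its $N^{-1/3}$-neighbourhood $Z'$ has measure $O(N^{-1/3})$. The Fourier coefficients of $f:=\phi^N*1_{Z'}$ are bounded by the $c_\Lambda$. Hence the mean of $f$ over the good tuples is $O(N^{-1/3}\int\phi^N+NQ^{-1/2})$.

Since $1-\phi(g)\asymp\mathrm{dist}(g,1)^2$, we have $\int\phi^N\gg N^{-d/2}$, and $f\ge\frac12\int\phi^N$ on $Z$ for large $N$. As $f\ge0$, the proportion of tuples landing in $Z$ is $O(N^{-1/3}+N^{1+d/2}Q^{-1/2})$. Take for $N$ a small power of $Q$.
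\end{proof}

\section{The Dwork operators}\label{dwork}
Call a sheaf $\SF$ \emph{basic} if it is lisse, pure and geometrically irreducible on a dense open $U\subset\BG_{m,k}$, and is not geometrically a Kummer sheaf. Write $S(\SF,\chi)$ for the sum of $\chi t_\SF$ over $U(k_n)$. The $L$-function $L(\SF\otimes\SL_\chi,T)=\prod(1-\alpha T)$ is a non-constant polynomial, and $S(\SF,\chi)=-\sum\alpha$.

\begin{lemma}\label{basic}
Each $S(N_\Lambda,\chi)$ is a fixed integral combination of sums $S(\SF,\chi)$ with $\SF$ basic.
\end{lemma}
\begin{proof}
The sheaf $N_\Lambda$ is a skyscraper or the middle extension of a shifted basic sheaf. So it suffices to treat the contribution of one Frobenius eigenvalue at one closed point $y$. This eigenvalue is a Weil number \cite{Del}, so it is the eigenvalue at $y$ of a pure constant twist of an Artin--Schreier sheaf. Subtract the sums of that sheaf over $\BG_m$ and over $\BG_m-\{y\}$.
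\end{proof}

Let $K$ be a finite extension of $\BQ_p$. A \emph{system} is a $K$-Banach space $V$, with norms in $|K|$, together with compact operators $\Psi_0,\dots,\Psi_{q-1}$. For $w=a_1\cdots a_n$ put $\Psi_w:=\Psi_{a_1}\cdots\Psi_{a_n}$. We use the Fredholm theory of \cite{Ser}.

\begin{theorem}\label{trace}
For every basic sheaf $\SF$ there are a system and a constant $C$ such that, for all words $w$ of length $n$,
\[
\det(1-T\Psi_w)=\prod_{j\ge0}L(\SF\otimes\SL_{\chi_w},Q^jT),
\]
and every inverse root $\alpha$ of $L(\SF\otimes\SL_{\chi_w},T)$ satisfies $|\alpha|\ge p^{-Cn}$.
\end{theorem}
\begin{proof}
An irreducible lisse sheaf on a curve with determinant of finite order has a crystalline companion, that is, an overconvergent $F$-isocrystal with the same Frobenius polynomials at all closed points \cite{Abe}. After twisting by a constant, this applies to $\SF$. The underlying module is free. So we obtain a matrix $\Phi(t)$ of overconvergent functions such that
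\[
t_\SF(x)=\Tr\Phi(\hat x^{q^{n-1}})\cdots\Phi(\hat x^q)\Phi(\hat x)\qquad(x\in U(k_n)),
\]
where $\hat x$ is the Teichm\"uller lift.

Let $g$ be a monic lift of an equation of $\BG_m-U$. Let $V$ be the space of vectors of analytic functions on the affinoid $\varrho\le|t|\le\varrho^{-1}$, $|g(t)|\ge\varrho$, with $\varrho<1$ close to $1$. Put
\[
(\Psi_af)(t):=q^{-1}\sum_{u^q=t}u^a\Phi(u)f(u).
\]
This function converges on the larger affinoid of parameter $\varrho^q$, so $\Psi_a$ is compact. The operator $\Psi_w$ has the same form, with $Q$ in place of $q$ and multiplier $u^{[w]}\Phi(u^{q^{n-1}})\cdots\Phi(u)$.

The Dwork--Reich trace formula \cite{Rei,Mon} says that $Q-1$ times the trace of such an operator is the sum of the traces of its multiplier at the Teichm\"uller points of $U(k_n)$. Thus $(Q-1)\Tr\Psi_w=S(\SF,\chi_w)$. Applying this to all powers of the word $w$ gives $L(T)=\det(1-T\Psi_w)/\det(1-QT\Psi_w)$, which is the product formula.

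In particular $|\alpha|\le p^{O(n)}$. The complex conjugate $\bar\alpha$ is an inverse root for a twist of the dual sheaf, so it satisfies a bound of the same kind. By \cite{Del}, $\alpha\bar\alpha$ is a power of $Q$ with bounded exponent. This gives the lower bound.
\end{proof}

For a compact operator $X$, let $\sigma_i(X)$ be its distance to the operators of rank less than $i$. By the theory of elementary divisors, $\sigma_1(X)\cdots\sigma_i(X)=\|\bigwedge^iX\|$. Let $a_1,a_2,\dots,b_1,b_2,\dots$ be independent uniform digits. By Kingman's subadditive ergodic theorem there are constants $\lambda_1\ge\lambda_2\ge\cdots$ such that, almost surely,
\[
t^{-1}\log\sigma_i(\Psi_{a_1\cdots a_t})\to\lambda_i,\qquad t^{-1}\log\sigma_i(\Psi_{b_t\cdots b_1})\to\lambda_i .
\]
Compactness gives $\lambda_i\to-\infty$. For the system of Theorem \ref{trace}, every $\lambda_i$ is finite, because $\Psi_w$ has the eigenvalues $Q^j\alpha$. The exterior power $\bigwedge^iV$ is a system whose first exponent is $\lambda_1+\dots+\lambda_i$.

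\section{Random products and the Frobenius eigenvalues}\label{random}
In this section we replace long products of Dwork operators by elements of a fixed algebraic group. Consider a system whose first exponent $\lambda$ is finite. Let $r$ be its multiplicity, and choose $\kappa>0$ with $\lambda_{r+1}<\lambda-\kappa$. A word $w$ is \emph{$e$-typical} if
\[
\big|\log\sigma_i(\Psi_w)-\lambda|w|\big|\le e\quad(i\le r),\qquad \sigma_{r+1}(\Psi_w)\le p^{(\lambda-\kappa)|w|}.
\]

\begin{lemma}\label{limit}
Almost surely there are bounded maps $\iota\colon K^r\to V$ and $\pi\colon V\to K^r$ with
\[
\Psi_{a_1\cdots a_t}=\iota X_t+O(p^{(\lambda-\kappa)t}),\qquad \Psi_{b_t\cdots b_1}=Y_t\pi+O(p^{(\lambda-\kappa)t}).
\]
Here $X_t\colon V\to K^r$ and $Y_t\colon K^r\to V$ have norms comparable to those of the left sides.
\end{lemma}
\begin{proof}
Write $\Psi_{a_1\cdots a_t}=P_t+E_t$, with $P_t$ of rank $r$ and $\|E_t\|=\sigma_{r+1}(\Psi_{a_1\cdots a_t})$. A unit vector in the image of $P_{t+1}$ has the form $P_{t+1}v$ with $\|v\|\le p^{-\lambda t+o(t)}$. Since
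\[
P_{t+1}v=P_t\Psi_{a_{t+1}}v+E_t\Psi_{a_{t+1}}v-E_{t+1}v,
\]
it lies within $O(p^{-\kappa' t})$ of the image of $P_t$, for some fixed $\kappa'>\kappa$. We can therefore parametrize these images by isometries $\iota_t\colon K^r\to V$ with $\|\iota_{t+1}-\iota_t\|\ll p^{-\kappa't}$. Let $\iota$ be their limit and write $P_t=\iota_tX_t$. The second formula follows by applying this argument to the transposes.
\end{proof}

Fix an integer $h\ge3$ and an infinite set of integers $n$, and put $l_n:=\lfloor n/h\rfloor$.

\begin{lemma}\label{base}
After passing to an infinite subset, there are integers $t_n\to\infty$ with $t_n=o(n)$, numbers $e_n=o(t_n)$, words $z=z_n$ of length $2t_n$, and maps $\iota,\pi$ with $\pi\iota=1$, such that $\gamma(w):=\pi\Psi_w\iota$ has the following properties.
\begin{enumerate}
\item The matrix $\gamma(w)$ is invertible for every word $w$.
\item We have $\|\gamma(z)^{\pm1}\|\le p^{(\pm2\lambda+o(1))t_n}$ and $\|\Psi_z-\iota\gamma(z)\pi\|\le p^{(2\lambda-\kappa+o(1))t_n}$. The first $t_n$ digits of $z$ are not all equal.
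\item A random word of any given length in $[n/2h,3n]$ is $e_n$-typical with probability $1-o(1)$.
\item A random word $w$ of length $l_n$ satisfies $\|\gamma(w)^{-1}\|\le p^{-\lambda l_n+4e_n}$ with probability $1-o(1)$.
\end{enumerate}
The same $t_n,e_n,z_n$ can be used for finitely many systems.
\end{lemma}
\begin{proof}
Choose $e_n=o(n)$ with $e_n\to\infty$ for which (3) holds, and put $t_n:=\lceil\sqrt{ne_n}\,\rceil$. Take $\iota,\pi$ from Lemma \ref{limit}. If $w$ is fixed, or is a typical word of length $t$, then
\[
\Psi_{b_t\cdots b_1wa_1\cdots a_t}=Y_t(\pi\Psi_w\iota)X_t+O(p^{\lambda(2t+|w|)-\kappa t+o(t)}).
\]
For fixed $w$, the word on the left is a random word conditioned on an event of fixed positive probability. So its $\sigma_r$ is $p^{(2\lambda+o(1))t}$ in probability, and $\pi\Psi_w\iota$ is almost surely invertible. In particular $\pi\iota$ is invertible, and we normalize it to be $1$. This proves (1).

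For $w$ random and $t=|w|=l_n$, the word on the left is uniform. Applying (3) to it and to its three parts gives the bound in (4), with probability $1-o(1)$ over all the digits.

Put $z:=a_1\cdots a_tb_t\cdots b_1$ with $t=t_n$. Then $\Psi_z=\iota X_tY_t\pi+O(p^{(2\lambda-\kappa+o(1))t})$. As $z$ is uniform, (2) holds in probability.

Along a subsequence, (2) and (4) therefore hold for almost every choice of the $a_i,b_i$. Fix one such choice.
\end{proof}

We now fix finitely many basic sheaves. For each of them, take the system $V$ of Theorem \ref{trace} and a number $c<-C$ such that neither $c$ nor $c-\log|q|$ is an exponent $\lambda_i$. List the systems $\bigwedge^iV$, up to the first $i$ with $\lambda_i<c$. Apply Lemma \ref{base} to all the listed systems. From now on $\gamma(w)\in\GL_r(K)$ denotes the direct sum of their matrices. A \emph{scalar} is a matrix which is scalar on each summand.

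\begin{definition}
Let $\Gamma\subset\GL_r$ be the algebraic group generated by the scalars and all the $\gamma(w)$. Let $H$ be the smallest closed normal subgroup of $\Gamma$ containing $\gamma(v)\gamma(v')^{-1}$ for all words $v,v'$ of equal length.
\end{definition}

We keep track of errors with a non-principal ultrafilter $\CU$ on the set of $n$. The phrase ``for most $n$'' refers to $\CU$. A sequence $x_n$ of numbers or operators is \emph{moderate} if $\lim_\CU t_n^{-1}\log\|x_n\|\le0$, and \emph{negligible} if this limit is negative.

The moderate sequences in $\overline K$, up to equality for most $n$, form a valuation ring $R$. Its maximal ideal consists of the negligible sequences, and its residue field $\BK$ is an algebraically closed extension of $\overline K$. We write $\equiv$ for congruence modulo negligible sequences.

For an operator attached to a word of length $l$, a tilde denotes division, on each summand, by the power of $p$ whose absolute value is closest to $p^{\lambda l}$. Let $B\in\Gamma(\BK)$ be the reduction of $\tilde\gamma(z)$.

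\begin{definition}
Fix words $v_1,\dots,v_l$ which do not depend on $n$. A word
\[
w=z\,v_1z\cdots v_lz\,u\,z
\]
of length $n$ is \emph{framed} if $u$ is regular in the following sense. Cut $u$ into $h$ blocks $u_1\cdots u_h$, all of length $l_n$ except $u_2$. Then $u$ is \emph{regular} if all $u_j$ and all $u_ju_{j+1}$ are $e_n$-typical, and $u_1,u_h$ satisfy the bound in Lemma \ref{base}(4).
\end{definition}

\begin{proposition}\label{closing}
Consider a sequence of framed words $w$, one for each $n$.
\begin{enumerate}
\item We have $\tilde\gamma(w)\in\Gamma(R)$ and
\[
\tilde\gamma(w)\equiv B\gamma(v_1)B\cdots\gamma(v_l)B\cdot C_1\cdots C_{h-1}.
\]
Here $C_j\in\GL_r(\BK)$ depends only on $u_ju_{j+1}$ and on the lengths of the $v_i$.
\item For most $n$, the limit $A_w:=\lim_{N\to\infty}\gamma(w^{N+1})\gamma(w^N)^{-1}$ exists in $\Gamma(K)$. Its class modulo $H$ depends only on $n$, and $\tilde A_w\equiv\tilde\gamma(w)$.
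\item On each listed system, the eigenvalues of $A_w$ are eigenvalues of $\Psi_w$ of absolute value $p^{\lambda n+o(n)}$. All other eigenvalues of $\Psi_w$ have absolute value at most $p^{\lambda n-\kappa l_n+o(n)}$.
\end{enumerate}
\end{proposition}
\begin{proof}
We work on one listed system at a time. By typicality, $\tilde\Psi_{u_j}\equiv\iota_j\pi_j$ for moderate maps $\iota_j\colon K^r\to V$ and $\pi_j\colon V\to K^r$ which depend only on $u_j$. Since $\sigma_r(\tilde\Psi_{u_ju_{j+1}})$ is not negligible, $\pi_j\iota_{j+1}$ lies in $\GL_r(R)$.

Since $\tilde\gamma(u_1)\equiv(\pi\iota_1)(\pi_1\iota)$ has a moderate inverse, $\pi\iota_1$ lies in $\GL_r(R)$. The same holds for $\pi_h\iota$. Using $\tilde\Psi_z\equiv\iota\tilde\gamma(z)\pi$, we find that $\tilde\gamma(w)$ is congruent to
\[
B\gamma(v_1)B\cdots\gamma(v_l)B\cdot(\pi\iota_1)(\pi_1\iota_2)\cdots(\pi_{h-1}\iota_h)(\pi_h\iota)B,
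\]
up to a bounded scalar which depends only on the lengths. This proves (1).

The word $w$ begins and ends with $z$. Hence $X:=\tilde\Psi_w=\iota g\pi+E$, with $g=\tilde\gamma(w)$ and $E$ negligible. Consider the maps $f\colon K^r\to V$ with $\pi f=1$ and $\|f-\iota\|\le1$. On this complete set,
\[
f\longmapsto Xf(\pi Xf)^{-1}=\iota+(1-\iota\pi)Ef\,(g+\pi Ef)^{-1}
\]
is a contraction. Its $N$-th iterate sends $\iota$ to $X^N\iota(\pi X^N\iota)^{-1}$. Its fixed point $f$ satisfies $Xf=fA$, where
\[
A=\pi Xf=\lim_N(\pi X^{N+1}\iota)(\pi X^N\iota)^{-1}\equiv g.
\]
Thus $A=\tilde A_w$. The class of $\gamma(w^N)$ modulo $H$ depends only on $Nn$, and (2) follows.

Finally, $A$ is the restriction of $X$ to an invariant subspace, and $A^{\pm1}$ is moderate. The block $u_1$ gives $\|\bigwedge^{r+1}X\|\le p^{-\kappa l_n+o(n)}$, which bounds the remaining eigenvalues. This proves (3).
\end{proof}

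\begin{corollary}\label{characters}
For each of the chosen basic sheaves there are characters $\xi,\xi'$ of representations of $\Gamma$ such that, for every sequence of framed words and most $n$,
\[
S(\SF,\chi_w)=Q\,\xi'(A_w)-\xi(A_w).
\]
\end{corollary}
\begin{proof}
Let $\beta_1,\beta_2,\dots$ be the eigenvalues of $\Psi_w$ on $V$, in order of decreasing absolute value. Let $A^{(i)}$ be the component of $A_w$ on $\bigwedge^iV$, with $A^{(0)}=1$. Proposition \ref{closing}(3), applied to the listed exterior powers, gives $|\beta_i|=p^{\lambda_in+o(n)}$ for the listed $i$.

Let $\lambda_{i+1}=\dots=\lambda_j>c$ be a maximal run of equal exponents. The same proposition shows that $A^{(i)}$ is the number $\beta_1\cdots\beta_i$, and that
\[
\beta_{i+1}+\dots+\beta_j=\Tr(A^{(i+1)})/A^{(i)}.
\]
This is the value at $A_w$ of a character of $\Gamma$. By Theorem \ref{trace}, the multiset of the $\beta$ is the union of the $\alpha$ and the $Q\beta$, and all $|\alpha|$ exceed $p^{cn}$. Therefore
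\[
\sum\alpha=\sum_{|\beta|>p^{cn}}\beta-Q\sum_{|Q\beta|>p^{cn}}\beta .
\]
By the choice of $c$, both sums on the right consist of complete runs.
\end{proof}

\section{The group of additive families}\label{additive}
We show that the values of $\gamma$ satisfy essentially no algebraic relations when the words vary additively. Fix positive integers $m,D$, and put $\Omega:=\{1,\dots,s\}\times\{1,\dots,D\}^m$. A family $\mathbf v=(v_{i,\omega})_{(i,\omega)\in\Omega}$ of words of equal length is \emph{additive} if there are integers $a_i$ and $a_{i,j,c}$ with
\[
[v_{i,\omega}]=a_i+\sum_{j=1}^m a_{i,j,\omega_j}.
\]
Let $\CT\subset\Gamma^\Omega$ be the algebraic group generated by the tuples $\gamma(\mathbf v)$, for $\mathbf v$ additive, and the diagonal scalars. It contains the diagonal copy of $\Gamma$. Put $\CT_0:=\CT\cap H^\Omega$.

\begin{theorem}\label{independence}
The group $\CT_0^0$ maps onto $(H^0/R_u(H))^\Omega$.
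\end{theorem}
\begin{proof}
A \emph{face} is a subset of $\Omega$ obtained by fixing $i$ and one coordinate $\omega_j$. The family which equals $v$ on a face and $v'$ elsewhere is additive. Since $\Gamma$ normalizes $\CT_0$, it follows that $\CT_0$ contains $H$, embedded diagonally along any face.

Take iterated commutators along the $m$ faces through a point of $\Omega$. This shows that $\CT_0$ contains $(H_m)^\Omega$, where $H_m$ is the $m$-th term of the lower central series of $H$.

The group $H/H_mR_u(H)$ is reductive and nilpotent. So its identity component is a central torus, and its commutator subgroup is finite. If the theorem fails, there are therefore characters $\psi_{i,\omega}\colon H\to\BG_m$, not all of finite order, whose product is trivial on $\CT_0$. Let $\psi=\psi_{i,\omega}$ have infinite order. Choose a finite extension $K'/K$ over which its finitely many $\Gamma$-conjugates are defined.

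Fix a length $l$. Let $v(a)$ be the word of length $l$ and value $a$, and put $f(a):=\psi(\gamma(v(a))\gamma(v(0))^{-1})$. For $a+m<q^l$ and $\epsilon\in\{0,1\}^m$, consider the additive family with value
\[
a+\sum_{j\,:\,\omega'_j=\omega_j}\epsilon_j
\]
at $(i,\omega')$, and value $a$ at the points with another first index. Write down the character relation for each $\epsilon$ and take the alternating product. At each point other than $(i,\omega)$, the value is independent of some $\epsilon_j$, so that point drops out. Hence the $m$-th multiplicative difference of $f$ is trivial, and
\[
f(a)=\prod_{j<m}c_j^{\binom aj}\qquad(0\le a<q^l)
\]
with $c_j\in K'^*$. In particular $f(a)/f(a')$ is a $p^{N-m}$-th power in $K'^*$ whenever $N\ge m$ and $a\equiv a'\bmod p^N$.

Let $v,v'$ have equal length. The values of $vz$ and $v'z$ are congruent modulo $q^{|z|}$. By Lemma \ref{base}(2), as $n\to\infty$,
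\[
\gamma(vz)\gamma(v'z)^{-1}\longrightarrow\gamma(v)\gamma(v')^{-1}.
\]
So $\psi(\gamma(v)\gamma(v')^{-1})$ lies in the intersection of the closed subgroups $(K'^*)^{p^N}$, which is a finite group. The same argument applies to each $\Gamma$-conjugate of $\psi$, since $\Gamma$ normalizes $\CT_0$. A fixed power of $\psi$ therefore kills all conjugates of the generators of $H$. This contradicts the choice of $\psi$.
\end{proof}

\begin{lemma}\label{dense}
The products $c\,\gamma(\mathbf v_1)B\cdots\gamma(\mathbf v_l)B$, with $c\in\Gamma(K)$ scalar and $\mathbf v_1,\dots,\mathbf v_l$ additive, are Zariski dense in $\CT_\BK$. Here $c$ and $B$ are embedded diagonally.
\end{lemma}
\begin{proof}
These products form a semigroup, so their closure is a group. The family of empty words shows that it contains $B$ and the scalars. Hence it contains every $\gamma(\mathbf v)$.
\end{proof}

\section{Determination of the relations}\label{relations}
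We attach to $\chi_w$ the point $[w]/(Q-1)=0.www\ldots$ of $\BR/\BZ$. Its digits occupy the positions $0,1,2,\dots$, taken modulo $n$. A tuple of characters thus gives a point $x\in(\BR/\BZ)^s$. The next proposition is the only place where Definition \ref{special} enters. It has nothing to do with sheaves, and we prove it in Section \ref{digitsection}.

\begin{proposition}\label{digits}
Suppose that a tuple which is not $\varepsilon$-special is given for infinitely many $n$. After passing to an infinite subset and replacing each $\chi_i$ by some $\chi_i^{q^{m_i}}$, there is $\delta>0$ with the following property.

Let $1\le W\le Q^{2\delta}$, and let $y$ be uniform in a coset of the group $\langle Wx\rangle$ in $(\frac1{Q-1}\BZ/\BZ)^s$. Let $J$ be an interval of at most $\delta n$ positions, and let $1\le j\le s$. Consider the digits of all the $y_i$ in the positions $[0,\delta n)$, together with the digits of $y_j$ in the positions $J$. Every possible assignment of these digits has $1+o(1)$ times its uniform probability. The error is uniform in all choices.
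\end{proposition}

\begin{theorem}\label{spread}
Let $P(\chi_1,\dots,\chi_s)$ be a polynomial, with algebraic coefficients, in finitely many sums $S(\SF,\chi_i)$ with $\SF$ basic. Suppose that, for infinitely many $n$, it vanishes at a tuple which is not $\varepsilon$-special. Then, for infinitely many $n$, it vanishes at $Q^{s-o(1)}$ tuples.
\end{theorem}
\begin{proof}
The sums are unchanged when $\chi_i$ is replaced by $\chi_i^q$, that is, when its word is rotated. So we may apply Proposition \ref{digits}. Take $h\ge3$ with $4/h\le\delta$, and apply Section \ref{random} to the sheaves occurring in $P$. Put $m:=s(h-1)$, and choose $D$ larger than $mr^2$ and $|H/H^0|$.

\smallskip\noindent\emph{Step 1: a dichotomy.}
By Corollary \ref{characters}, on framed words we have
\[
P(\chi_{w_1},\dots,\chi_{w_s})=F_n(A_{w_1},\dots,A_{w_s}),
\]
where $F_n$ is a polynomial in fixed characters of $\Gamma^s$, of bounded degree. Let $A:=A_{w_0}$ for one sequence of framed words $w_0$. Then $A^{-1}A_w\in H(R)$ for every sequence of framed words $w$.

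The functions $\nu\mapsto F_n(A\nu_1,\dots,A\nu_s)$ on $H^s$ lie in a fixed finite-dimensional space of regular functions invariant under $R_u(H)^s$.

Suppose first that, for most $n$, this function vanishes identically on a component $H^{(1)}\times\dots\times H^{(s)}$. The group $\CT$ contains $H$ along each face. By Lemma \ref{dense}, some product in that lemma therefore has entries in every component of a coset of $H$.

For a regular $u$, these entries give finitely many framed words $w$ with the same part $u$. By Proposition \ref{closing}, the reductions of the corresponding elements $A^{-1}A_w$ meet every component of $H$. An element of $H(R)$ lies in the same component as its reduction. So, for most $n$ and every regular $u$, one of these words has $A^{-1}A_w\in H^{(i)}$.

There are $q^{n-O(t_n)}$ regular words $u$. Hence $P$ vanishes on a product of $s$ sets of size $Q^{1-o(1)}$, as required.

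Suppose now that the function is non-zero on every component for most $n$. On each component, divide it by its largest coordinate in a fixed basis and reduce to $\BK$. We obtain a closed, nowhere dense, $R_u(H)^s$-stable subset $Z\subset H^s_\BK$ such that, for sequences of framed words,
\begin{equation}\label{inZ}
P(\chi_{w_1},\dots,\chi_{w_s})=0\quad\Longrightarrow\quad \big(\tilde A^{-1}\tilde\gamma(w_i)\big)_i\in Z
\end{equation}
after reduction. We will show that this leads to a contradiction.

\smallskip\noindent\emph{Step 2: counting parameters.}
Index the $m$ axes of the grid $\{1,\dots,D\}^m$ by the pairs $(i,j)$ with $1\le i\le s$ and $1\le j<h$. Call $g\in\CT(\BK)$ \emph{bad} if there are matrices $C_{i,j}(\omega)\in\GL_r(\BK)$, with $C_{i,j}$ independent of the coordinate $\omega_{(i,j)}$, such that
\begin{equation}\label{bad}
\big(\tilde A^{-1}B\,g_{i,\omega}\,C_{i,1}(\omega)\cdots C_{i,h-1}(\omega)\big)_i\in Z\qquad\text{for all }\omega.
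\end{equation}
The matrices $C_{i,j}(\omega)$ range over a variety of dimension $mD^{m-1}r^2$.

Fix these matrices. At each $\omega$, condition \eqref{bad} is either impossible, or confines $(g_{i,\omega})_i$ to a two-sided translate of $Z$ by elements of $\Gamma^s$. Such a translate is $R_u(H)^s$-stable and nowhere dense in a coset of $H^s$. By Theorem \ref{independence}, the $D^m$ conditions together have codimension at least $D^m$ in every coset of $\CT_0^0$.

Since $D>mr^2$, the bad elements form a constructible set of dimension less than $\dim\CT$. This set is stable under the diagonal scalars. By Lemma \ref{dense}, there is a product
\[
g=\gamma(\mathbf v_1)B\cdots\gamma(\mathbf v_l)B
\]
which is not bad.

Let $c_{i,\omega}$ be the word $zz\,v_1z\cdots v_lz$ formed from the $(i,\omega)$-entries of $\mathbf v_1,\dots,\mathbf v_l$. Its length is $l_0=O(t_n)$. If $u$ is regular, then $c_{i,\omega}u$ is a rotation of a framed word. The family $(c_{i,\omega})$ is additive, so we can write
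\[
[c_{i,\omega}]=[c_i]+\sum_{\mu}a_{i,\mu,\omega_\mu},
\]
where $\mu$ runs over the axes and $\min_ca_{i,\mu,c}=0$. Here $c_i$ is one of the $c_{i,\omega}$. All these words begin with $z$, so $0\le a_{i,\mu,c}<q^{l_0-2t_n}$.

\smallskip\noindent\emph{Step 3: a grid of Galois conjugates.}
Let $E$ be a number field containing the coefficients of $P$ and the Frobenius traces of its sheaves \cite{Laf}. Choose $f$ such that $\BQ(\zeta_f)$ contains the maximal abelian subfield of $E$. Let $x$ be the point attached to the given tuple, and let $d$ be its order. Then $P$ vanishes at $ax$ whenever $a\equiv1\bmod f$ and $(a,d)=1$.

Let $W=Q^{o(1)}$ be the product of $f$ and all primes up to $n/\sqrt{\log n}$. Put $t:=t_n$. For an axis $\mu=(i,j)$, let $J_\mu$ be the interval of positions occupied by $u_ju_{j+1}$ in a word $c_{i,\omega}u$. Let $J'_\mu$ consist of the next $t$ positions, modulo $n$.

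By Proposition \ref{digits}, for each axis $\mu=(i,j)$ and each $1\le c\le D$ there is $y^{\mu,c}\in\langle Wx\rangle$ such that:
\begin{itemize}
\item for every $i'$, the coordinate $y^{\mu,c}_{i'}$ begins with the $l_0$-digit expansion of $a_{i',\mu,c}$, followed by $t$ zeros;
\item the digits of $y^{\mu,c}_i$ vanish on $J_\mu\cup J'_\mu$.
\end{itemize}
These demands are compatible, because both prescribe zeros wherever they overlap. Choose $y^0$ uniformly among the points of $x+\langle Wx\rangle$ whose coordinates begin with the words $c_i$, and put
\[
y^\omega:=y^0+\sum_\mu y^{\mu,\omega_\mu}.
\]

For fixed $\omega$, the point $y^\omega$ is uniform on the part of the coset which lies in a certain box of side $q^{-l_0}$. This box is a translate, by at most $mq^{-l_0-t}$ in each coordinate, of the box of points beginning with the words $c_{i,\omega}$. By Proposition \ref{digits}, the law of $y^\omega$ is within $o(1)$, in total variation, of the uniform law on the points of the coset in the latter box. It follows that each of the following holds with probability $1-o(1)$.
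\begin{enumerate}
\item[(a)] Each $y^\omega_i$ has a word $c_{i,\omega}u_{i,\omega}$ with $u_{i,\omega}$ regular.
\item[(b)] For each $\mu=(i,j)$, the digits of $y_i^\omega$ on $J'_\mu$ are not all equal.
\item[(c)] The point $y^\omega$ generates $\langle x\rangle$.
\end{enumerate}
Statements (a) and (b) follow from Proposition \ref{digits} and Lemma \ref{base}. For $j=h-1$, the digits in (b) are the first $t$ digits of $z$.

For (c), write $y^\omega=ax$ with $a\equiv1\bmod W$. We must exclude that some prime $\varpi\mid d$ with $\varpi>n/\sqrt{\log n}$ divides $a$. Under the uniform law on the box, this has probability $O(1/\varpi)$ if $\varpi\le Q^\delta$, by Proposition \ref{digits} for $\varpi W$. For larger $\varpi$ it has probability at most $Q^{o(1)}/\varpi$. As $d$ has $O(n/\log n)$ prime factors, the total is $o(1)$.

The grid is finite. So for large $n$ we can fix $y^0$ such that (a), (b) and (c) hold for all $\omega$.

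\smallskip\noindent\emph{Step 4: the contradiction.}
Suppose that $\omega$ and $\omega'$ differ only on the axis $\mu=(i,j)$. Then $y_i^\omega-y_i^{\omega'}$ is a difference of two numbers whose digits vanish on $J_\mu\cup J'_\mu$. By (b), no carry reaches $J_\mu$, so $y_i^\omega$ and $y_i^{\omega'}$ have the same digits there.

Thus the factor $C_j$ which Proposition \ref{closing}(1) attaches to $u_{i,\omega}$ is independent of $\omega_{(i,j)}$. By (c), $P$ vanishes at every $y^\omega$. Now (a) and \eqref{inZ} show that $g$ satisfies \eqref{bad}. This contradicts the choice of $g$.
\end{proof}

We can now prove the main theorem. Let $M_i$, $G_i$ and $F$ be as in the introduction.

\begin{theorem}\label{main}
For every $\varepsilon>0$ there is $n_0$ such that, for $n\ge n_0$, every tuple of good characters of $k_n^*$ with $F(\theta_{\chi_1},\dots,\theta_{\chi_s})=0$ is $\varepsilon$-special.
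\end{theorem}
\begin{proof}
By Lemma \ref{basic}, on good tuples $F(\theta_{\chi_1},\dots,\theta_{\chi_s})$ is a polynomial $P$ as in Theorem \ref{spread}. If the statement fails, then $P$ has $Q^{s-o(1)}$ zeros for infinitely many $n$. Only $O(Q^{s-1})$ tuples are not good, so this contradicts Proposition \ref{saving}.
\end{proof}

\begin{corollary}\label{count}
Let $p_0$ be the least prime factor of $[k_n:\BF_p]$. The number of good tuples with $F(\theta_{\chi_1},\dots,\theta_{\chi_s})=0$ is at most $Q^{s-1+1/p_0+o(1)}$.
\end{corollary}
\begin{proof}
For $1<p^m<Q$ we have $\gcd(p^m\pm1,Q-1)\le Q^{1/p_0}+1$. So there are at most $Q^{s-1+1/p_0+3\varepsilon+o(1)}$ tuples which are $\varepsilon$-special. Let $\varepsilon\to0$.
\end{proof}

\section{Relations between two characters}
Theorem \ref{main} places a pair of related characters in a one-parameter family. For characters of large order, Deligne's estimates apply inside that family.

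\begin{theorem}\label{pairs}
Let $s=2$, let $G_1,G_2$ be connected, and let $\varepsilon>0$. There is $C$ with the following property. If $n\ge C$, if $\chi_1,\chi_2$ have order at least $Q^{1/2+\varepsilon}$, and if $F(\theta_{\chi_1},\theta_{\chi_2})=0$, then
\[
\chi_1^a=\chi_2^{bp^m}\qquad\text{for some $m$ and some }0<|a|,|b|\le C.
\]
If $M_1=M_2$ is irreducible and $F=\Tr g_1-\Tr g_2$, we can take $b=\pm a$.
\end{theorem}
\begin{proof}
Apply Theorem \ref{main} with an exponent $\delta$ which is small compared with $\varepsilon$. Case (1) of Definition \ref{special} would bound the order of some $\chi_i$ by $Q^\delta(\sqrt Q+1)$. So we are in case (2).

After a Frobenius twist, $\rho:=\chi_1^a\chi_2^{-b}$ has order at most $Q^\delta$ for some coprime integers $0<|a|,|b|\le Q^\delta$. Write $ua+vb=1$ and put $\eta:=\chi_1^v\chi_2^u$. Then
\[
\chi_1=\eta^b\rho^u,\qquad\chi_2=\eta^a\rho^{-v}.
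\]
Let $d$ be the order of the pair, and take $f$ as in Step 3 above. Let $\mathcal O$ be the set of $\eta^j$ with $(j,d)=1$ and $j\equiv1$ modulo $f\cdot\mathrm{ord}(\rho)$. Then $|\mathcal O|\ge Q^{1/2+\varepsilon-2\delta}$, and the relation persists when $\eta$ is replaced by any element of $\mathcal O$. By M\"obius inversion, the indicator function of $\mathcal O$ is a signed sum of $Q^{o(1)}$ indicator functions of cosets of subgroups.

On the maximal compact subgroup, expand
\[
|F|^2=\sum c_{\Lambda_1,\Lambda_2}\Tr\Lambda_1\cdot\overline{\Tr\Lambda_2}.
\]
The constant term is positive. For another term, put
\[
N_1:=[b]_*(N_{\Lambda_1}\otimes\SL_{\rho^u}),\qquad N_2:=[a]_*(N_{\Lambda_2}\otimes\SL_{\rho^{-v}}),
\]
where $[a]$ is the $a$-th power map. The corresponding product of traces is
\[
S(N_1,\eta)\overline{S(N_2,\eta)}=\sum_x\eta(x)\kappa(x),\qquad \kappa(x):=\sum_yt_{N_1}(xy)\overline{t_{N_2}(y)}.
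\]
By orthogonality, its sum over any coset is at most $Q\max|\kappa|$ in absolute value.

Since $G_i$ is connected, it has no non-trivial character of finite order. So the category of $M_i$ contains no skyscraper supported away from $1$. Consequently $N_{\Lambda_i}$ is not punctual when $\Lambda_i\ne1$, and it is not geometrically isomorphic to a non-trivial translate of itself. By Mackey's criterion, $N_i$ is geometrically irreducible.

The rank of $N_i$ is $O(Q^\delta)$. Its Euler characteristic and its number of singular points are bounded. Deligne's theorem \cite{Del} and the Euler--Poincar\'e formula now give $\max|\kappa|\ll Q^{-1/2+O(\delta)}$, unless both $\Lambda_i$ are non-trivial and $N_1$ is geometrically a translate of $N_2$. Outside this case, the mean of the term over $\mathcal O$ is $o(1)$. The mean of $|F|^2$ is zero, so the exceptional case occurs for some term.

Let $a',b'$ be the prime-to-$p$ parts of $|a|,|b|$. Comparing ranks gives
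\[
b'\rk N_{\Lambda_1}=a'\rk N_{\Lambda_2}=:r.
\]
As $a',b'$ are coprime and only finitely many $\Lambda_i$ occur, $a'$, $b'$ and $r$ are bounded.

Pull both sheaves back by $[ab]$ and compare their determinants on the inertia group at $0$. The determinants of the $N_{\Lambda_i}$ have finite order on inertia at $0$ and $\infty$. Hence $\rho^{uar}$ and $\rho^{-vbr}$ differ by a character of bounded order. So $\rho$ has bounded order, which proves the first statement.

For $F=\Tr g_1-\Tr g_2$ and $M_1=M_2$ irreducible, the only terms with both $\Lambda_i$ non-trivial have $\Lambda_1=\Lambda_2$. Then $a'=b'=1$.
\end{proof}

\begin{corollary}\label{degree}
Let $M$ be irreducible, with $G$ connected and non-trivial, and let $\varepsilon>0$. For large $n$, characters of order at least $Q^{1/2+\varepsilon}$ with $S(M,\chi)=S(M,\chi')$ satisfy $\chi'^{\,a}=\chi^{\pm ap^m}$ with $a\ge1$ bounded. If $\chi$ has order $d\ge Q^{1/2+\varepsilon}$, then $S(M,\chi)$ has degree $\asymp\varphi(d)/n$. The function $S(M,\cdot)$ takes $\asymp Q/n$ distinct values on $\widehat{k_n^*}$.
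\end{corollary}
\begin{proof}
The first statement is part of Theorem \ref{pairs}. It shows that each value is taken $O(n)$ times on the characters of order at least $Q^{1/2+\varepsilon}$. Each such value is taken at least $n$ times, since these characters have Frobenius orbits of size $n$.

The conjugates of $S(M,\chi)$ over the trace field of $M$ are the values $S(M,\chi^j)$, where $j$ runs over a subgroup of bounded index in $(\BZ/d)^*$. This gives the degree. Only $Q^{1/2+\varepsilon+o(1)}$ characters have smaller order, and taking $\varepsilon=1/4$ gives the last statement.
\end{proof}

\section{Digits of multiples}\label{digitsection}
It remains to prove Proposition \ref{digits}. Let $x=(x_1,\dots,x_s)$ be attached to a tuple which is not $\varepsilon$-special. In particular each $x_i$ has order greater than $Q^\varepsilon$. Multiplication by $q$ has order dividing $n$ on these points, so $q^mx_j$ makes sense for negative $m$. Consider relations
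\begin{equation}\label{rel}
\sum_ia_ix_i=bq^mx_j,\qquad |m|\le n/2.
\end{equation}
The \emph{height} of \eqref{rel} is the maximum of $|b|$ and the $|a_i|$. The relation is \emph{trivial} if $a_j=bq^m$ and $a_i=0$ for $i\ne j$.

\begin{lemma}\label{twoterm}
There is $\delta_0>0$ such that, for large $n$, every relation $ax_i=bq^mx_j$ of height at most $Q^{\delta_0}$ is trivial.
\end{lemma}
\begin{proof}
Take $\delta_0<1/2$ with $4\sqrt{\delta_0}\le\min(\varepsilon,1)$. Only the case $i=j$ and $ab\ne0$ needs an argument. By Dirichlet's theorem, there is $1\le e\le2\delta_0^{-1/2}$ with $em\equiv m'\bmod n$ and $|m'|\le\sqrt{\delta_0}\,n$.

Then $a^e\equiv b^eq^{m'}$ modulo the order of $x_i$. After clearing denominators, both sides are at most $Q^{3\sqrt{\delta_0}}$ in absolute value, so they are equal. Hence $a=\pm p^{c}b$ for an integer $c$ with $p^{|c|}\le Q^{\delta_0}$.

It follows that $b(q^mp^{-c}\mp1)x_i=0$, where $Q^{-1}<q^mp^{-c}<Q$. Since case (1) of Definition \ref{special} is excluded, $p^c=q^m$. Since $2bx_i\ne0$, we get $a=bq^m$.
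\end{proof}

\begin{lemma}\label{multiterm}
After passing to an infinite subset and replacing each $x_i$ by some $q^{m_i}x_i$, there is $\delta_1>0$ such that every relation \eqref{rel} of height at most $Q^{\delta_1}$ is trivial.
\end{lemma}
\begin{proof}
Fix a non-principal ultrafilter on the set of $n$. Call a sequence of integers \emph{small} if it is $Q^{o(1)}$ along this ultrafilter. Let $\BF$ be the fraction field of the ring of small sequences.

Localize the ultraproduct of the groups $\frac1{Q-1}\BZ/\BZ$ at the non-zero small sequences. The result is an $\BF$-vector space. For $\tau\in\BR/\BZ$, let $L_j(\tau)$ be the line spanned by $q^mx_j$, where $m/n\to\tau$. It does not depend on the choice of the sequence $m$.

Call a set of pairs $(j,\tau)$ \emph{short} if $j$ is fixed and $\tau$ lies in an arc of length $\delta_0/2$. We claim that the lines indexed by a union of two short sets are linearly independent.

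Indeed, a dependence can be collected into a two-term relation of height at most $Q^{\delta_0/2+o(1)}$. By Lemma \ref{twoterm}, this relation is trivial. That gives vanishing sums $\sum c_eq^{m_e}$ of rational numbers, with small $c_e$ and with distinct limits of $m_e/n$. All the $c_e$ are then zero, which proves the claim. In particular, a finite-dimensional subspace contains only finitely many of the lines.

We now choose $\tau_1,\dots,\tau_s$ inductively, so that $L_1(\tau_1)+\dots+L_i(\tau_i)$ has dimension $i$ and contains no other line $L_j(\tau)$. Let $E$ be the sum of the first $i-1$ lines. Suppose that no choice of $\tau_i$ works. Then every $E+L_i(\tau)$ contains a further line $L'(\tau)\not\subset E$.

These spaces take infinitely many values, and two distinct ones meet in $E$. So there are infinitely many $\tau$ for which all the lines $L_i(\tau)$ and $L'(\tau)$ are distinct. By the pigeonhole principle, we can select $i$ of them such that the lines $L_i(\tau)$ are indexed by one short set and the lines $L'(\tau)$ by another.

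By the claim, the $i$ planes $L_i(\tau)+L'(\tau)$ are independent. Each of them meets $E$ non-trivially. This contradicts $\dim E=i-1$.

Twist the $x_i$ so that all $\tau_i=0$. If no $\delta_1$ works for most $n$, there is a sequence of non-trivial relations \eqref{rel} of small height. If $b\neq0$, the line of $q^mx_j$ lies in $\sum L_i(0)$, so $m=o(n)$. In all cases we obtain a non-trivial $\BF$-linear relation between $x_1,\dots,x_s$, which is impossible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{digits}]
We use a standard fact from the geometry of numbers. Suppose that a finite subgroup of $(\BR/\BZ)^N$ is annihilated by no non-zero integer vector of size less than $T$. By transference, its inverse image in $\BR^N$ has covering radius $O_N(1/T)$. So each of its cosets gives a box with sides at least $L\ge1/T$ its Lebesgue measure, up to a factor $1+O_N(1/TL)$.

Put $\delta:=\delta_1/100$. Let $m$ be the first position of $J$, chosen with $|m|\le n/2$.

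If $|m|\ge\delta_1n/4$, map $\langle Wx\rangle$ to $(\BR/\BZ)^{s+1}$ by $y\mapsto(y,q^my_j)$. A non-zero trivial relation with this $m$ has height at least $q^{|m|}$. By Lemma \ref{multiterm}, we can therefore take $T=Q^{\delta_1/4}$. The prescribed digits define a box with sides at least $q^{-1}Q^{-\delta}$.

If $|m|<\delta_1n/4$, map $\langle Wx\rangle$ to $(\BR/\BZ)^s$ by multiplying the $j$-th coordinate by $q^{\min(m,0)}$. By Lemma \ref{multiterm}, we can take $T=Q^{\delta_1/2}$. The prescribed digits define a disjoint union of boxes with sides at least $Q^{-\delta_1/4-2\delta}$.

In both cases $TL$ is at least a positive power of $Q$, which proves the proposition.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Abe} T. Abe, \emph{Langlands correspondence for isocrystals and the existence of crystalline companions for curves}, J. Amer. Math. Soc. 31 (2018).
\bibitem{BNS} L. Babai, N. Nisan and M. Szegedy, \emph{Multiparty protocols, pseudorandom generators for logspace, and time-space trade-offs}, J. Comput. System Sci. 45 (1992).
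\bibitem{BS} A. Bah and K. V. Shuddhodan, \emph{Uniform stratified vanishing and equidistribution on $\BG_m^d$}, arXiv:2608.00304.
\bibitem{Del} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\bibitem{FFK} A. Forey, J. Fres\'an and E. Kowalski, \emph{Arithmetic Fourier transforms over finite fields}, arXiv:2109.11961.
\bibitem{GS} M. Goldstein and W. Schlag, \emph{H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions}, Ann. of Math. 154 (2001).
\bibitem{HK} B. Host and B. Kra, \emph{Nonconventional ergodic averages and nilmanifolds}, Ann. of Math. 161 (2005).
\bibitem{Katz} N. M. Katz, \emph{Convolution and equidistribution}, Ann. of Math. Studies 180, Princeton, 2012.
\bibitem{Laf} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).
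\bibitem{Mon} P. Monsky, \emph{Formal cohomology III: fixed point theorems}, Ann. of Math. 93 (1971).
\bibitem{Pila} J. Pila, \emph{O-minimality and the Andr\'e--Oort conjecture for $\mathbb C^n$}, Ann. of Math. 173 (2011).
\bibitem{Rag} M. S. Raghunathan, \emph{A proof of Oseledec's multiplicative ergodic theorem}, Israel J. Math. 32 (1979).
\bibitem{Rei} D. Reich, \emph{A $p$-adic fixed point formula}, Amer. J. Math. 91 (1969).
\bibitem{Roh} D. Rohrlich, \emph{On $L$-functions of elliptic curves and cyclotomic towers}, Invent. Math. 75 (1984).
\bibitem{RL} A. Rojas-Le\'on, \emph{Equidistribution and independence of Gauss sums}, arXiv:2207.12439.
\bibitem{Ser} J.-P. Serre, \emph{Endomorphismes compl\`etement continus des espaces de Banach $p$-adiques}, Publ. Math. IH\'ES 12 (1962).
\bibitem{Spi} L. Spiegelhofer, \emph{The level of distribution of the Thue--Morse sequence}, Compos. Math. 156 (2020).
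\bibitem{Ulm} D. Ulmer, \emph{$L$-functions with large analytic rank and abelian varieties with large algebraic rank over function fields}, Invent. Math. 167 (2007).
\bibitem{Zur} B. Zurbuchen, \emph{Hypergeometric sheaves with tannakian monodromy group $G_2$}, arXiv preprint, 2024.
\bibitem{Zur2} B. Zurbuchen, \emph{Equidistribution for Tannakian monodromy groups}, arXiv:2602.21878.
\end{thebibliography}
\end{document}
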